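\documentclass[a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Cinf}{C^\infty}
\newcommand{\Cinfc}{C^\infty_{\mathrm c}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gc}{\mathcal{G}_{\mathrm c}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\lara}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Wick}{\mathrm{Wick}}
\newcommand{\sh}{\mathbin{\sharp}}

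\begin{document}

\title{\bf Microlocal analysis with non-smooth coefficients: the sharp regularity threshold for local solvability under condition (P)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much regularity of the coefficients the Nirenberg--Treves--Beals--Fefferman theorem requires. A differential operator of principal type satisfying condition (P) is locally solvable, with the loss of one derivative, as soon as its principal coefficients are $C^{1,1}$ and the others are bounded. This holds for every order and dimension. The threshold is sharp: we construct a non-solvable second order operator in $\R^3$ which satisfies (P) and has coefficients in $C^{1,\theta}$ for all $\theta<1$. The same threshold appears for solvability in the dual of a Colombeau algebra.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

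Microlocal analysis in Colombeau algebras was developed in order to study equations whose coefficients are not smooth. In \cite{G06} Garetto carried it over to the dual $\LL(\Gc(\Om),\wt\C)$, where the kernels of generalized operators live, and proved that a basic functional $T$ is as regular as $PT$ wherever $P$ is slow scale micro-elliptic. She later obtained local solvability in the dual from parametrices, from comparison with constant coefficient operators and from lower bounds for the adjoint \cite{G09}. These results lead to a question which does not depend on the chosen theory of generalized functions: how rough can the coefficients be if one wants to control the equation \emph{on} its characteristic set?

The first case to understand is that of operators of principal type. When the coefficients are smooth, such a differential operator is locally solvable if and only if it satisfies condition (P) of Nirenberg and Treves. Sufficiency was proved in \cite{NT} for analytic coefficients and by Beals and Fefferman \cite{BF} in general; necessity is due to Moyer and H\"ormander \cite[Section 26.4]{H}. The pseudodifferential counterpart was settled by Dencker \cite{D}, see also Lerner \cite{L06}. The sufficiency proofs straighten the real part of the symbol by a canonical transformation and then use a refined symbolic calculus. They consume a large and unspecified number of derivatives.

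Low regularity results are available for special classes. For first order operators Hounie \cite{Ho} showed that Lipschitz coefficients suffice, and Jacobowitz \cite{J} that H\"older coefficients do not. Two derivatives suffice for principally normal operators, where the bracket $\{\re p,\im p\}$ is controlled by the principal symbol $p$; see Tataru \cite{T} and Koch and Tataru \cite{KT}. Condition (P) gives no such control. To our knowledge the threshold for general operators satisfying (P) was not known.

We prove that it is $C^{1,1}$:
\begin{itemize}
\item[(a)] \emph{Let $P$ be of order $m$ and of principal type, with $C^{1,1}$ principal coefficients and bounded lower order coefficients. If $P$ satisfies {\rm(P)}, then $Pu=F$ has a local solution $u\in H^{m-1}$ for every $F\in L^2$} (Theorem \ref{theo_main}).
\item[(b)] \emph{There is a second order operator of principal type in $\R^3$, satisfying {\rm(P)} and with coefficients in $C^{1,\theta}$ for every $\theta<1$, such that for some smooth $F$ the equation $Pu=F$ has no integrable solution in any neighborhood of the origin} (Theorem \ref{theo_counter}).
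\end{itemize}
In particular Hounie's theorem does not extend to higher order.

The proof of (a) uses no normal form for the real part. By condition (P), the hypersurfaces of phase space across which the imaginary part changes sign are carried along by the flow of the real part. We restrict the wave packet transform of the solution to these hypersurfaces, which are only Lipschitz. There the equation splits, up to bounded errors, into a family of planar complex vector fields with Lipschitz coefficients, and Hounie's estimate applies to each of them. This trace controls the solution near the hypersurfaces, and a multiplier controls the rest. Several ingredients are borrowed. The fact that wave packets \cite{CF} turn a pseudodifferential operator into a vector field, with an error measured by two derivatives of the symbol, comes from \cite{T,KT}; compare \cite{S}. The localization according to the size of the gradient goes back to \cite{BF}, and the use of a signed distance function to \cite{D,L06}.

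The paper is organized as follows. Section \ref{sec_tools} recalls the wave packet transform and proves the planar estimate. Section \ref{sec_evol} contains the central result, an estimate for evolution operators which involves only the second derivatives of the symbol. Section \ref{sec_solv} derives (a) from it. Section \ref{sec_counter} constructs the example (b) from an oscillating potential which preserves the sign of the momentum along rays but reverses it for waves. Section \ref{sec_dual} returns to the dual of a Colombeau algebra.

\subsection{Notions of Weyl calculus and commutator estimates}

Points of $\R^{2N}$ are written $w=(x,\xi)$. The Hamilton field of $p$ is $H_p=p_\xi\cdot\partial_x-p_x\cdot\partial_\xi$. As a vector, $H_p=J\nabla p$ with $J$ orthogonal. We denote by $\|\cdot\|$ and $(\cdot,\cdot)$ the norm and the scalar product of $L^2$.

A \emph{weight} is a positive function with $m(w)\le Cm(w')\lara{w-w'}^k$, and $S(m)$ is the class of symbols all of whose derivatives, including the zeroth, are $O(m)$. Membership in a symbol class and the sign $\lesssim$ always refer to uniform bounds. In Sections \ref{sec_tools} and \ref{sec_evol} these depend only on $N$ and on the bounds stated in the hypotheses. We write $p^w$ for the Weyl quantization and $\sh$ for the composition of symbols. The following facts are standard \cite[Sections 18.4--18.6]{H}, \cite[Chapter 2]{L10}.
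\begin{itemize}
\item[(W1)] Symbols in $S(1)$ give bounded operators on $L^2$, and $S(m_1)\sh S(m_2)\subseteq S(m_1m_2)$.
\item[(W2)] If $k$ and the second derivatives of $p$ are in $S(1)$, then $i[p^w,k^w]-(H_pk)^w$ and $p(x,D)-p^w$ are bounded on $L^2$.
\item[(W3)] If $\ell$ is real and affine, then $g_1(\ell)\sh g_2(\ell)=(g_1g_2)(\ell)$.
\end{itemize}

We also use the theorem of Calder\'on and Coifman--Meyer \cite{CM}: if $c$ is Lipschitz and $A$ has symbol in $S^1_{1,0}$, then $[A,c]$ is bounded on $L^2$, with norm controlled by $\|\nabla c\|_\infty$ and finitely many seminorms of the symbol. For Fourier multipliers $A_0,A_1$ with symbols in $S^0_{1,0}$ and $S^1_{1,0}$ it follows that
\begin{equation}\label{comm}
[A_0,c]A_1\quad\text{and}\quad \lara{D}^{1/2}c\lara{D}^{1/2}-c\lara{D}\quad\text{are bounded on $L^2$.}
\end{equation}
Indeed, the first operator is $[A_0A_1,c]-A_0[A_1,c]$. For the second, interpolate the analytic family $[\lara{D}^z,c]\lara{D}^{1-z}$ between $\re z=0$ and $\re z=1$.

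\section{Wave packets and complex vector fields}\label{sec_tools}

This section collects the two known tools on which the proof rests, in the form in which they will be used.

\subsection{The wave packet transform}

Let $\phi_w(y)=\pi^{-N/4}e^{i\xi\cdot(y-x)-|y-x|^2/2}$ and $Wu(w)=(2\pi)^{-N/2}(u,\phi_w)$. Then $W:L^2(\R^N)\to L^2(\R^{2N})$ is an isometry, and the kernel of $WW^*$ has modulus $(2\pi)^{-N}e^{-|w-w'|^2/4}$. For a function or a measure $p$ we set $\wt p=p*\pi^{-N}e^{-|\cdot|^2}$. The Wick quantization is
\[
p^{\Wick}=W^*pW=\wt p^{\,w},
\]
and it is nonnegative when $p$ is \cite[Section 2.4]{L10}.

Put $\K v=e^{-|\cdot|^2/8}*|v|$, so that $|Wu|\lesssim\K Wu$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{trace}
\|\K v\|_{L^2(\mu)}\lesssim\|v\|\qquad\text{if $\mu$ is a measure with $\mu(B(w,1))\lesssim1$ for all $w$.}
\end{equation}
If $E\in S(m)$, integration by parts gives $|(E^w\phi_w,\phi_{w'})|\lesssim m(w)^{1/2}m(w')^{1/2}\lara{w-w'}^{-2N-1}$. Hence, by Schur's lemma,
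\begin{equation}\label{weighted}
|(E^wu,u)|\lesssim\int m|Wu|^2\,dw .
\end{equation}

\begin{proposition}\label{prop_conj}
Let $p\in C^{1,1}(\R^{2N})$ be bounded, with $|\nabla^2p|\le1$. Then, pointwise,
\[
\big|Wp^{\Wick}u-(-iH_p+p-\xi\cdot p_\xi)Wu\big|\lesssim\K Wu .
\]
\end{proposition}
\begin{proof}
We have $WD_y=D_xW$ and $Wy=(x-D_\xi)W$, so the left-hand side vanishes for affine symbols. At a given point $w$ it is therefore equal to $|WW^*((p-\ell)Wu)(w)|$, where $\ell$ is the affine Taylor polynomial of $p$ at $w$. It remains to use $|(p-\ell)(w')|\le|w-w'|^2$.
\end{proof}

\subsection{Planar vector fields with Lipschitz coefficients}

The next estimate is essentially that of Hounie \cite{Ho}.

\begin{proposition}\label{prop_planar}
Let $b,c$ be real measurable functions on $[0,\delta]\times\R$ with $c\ge0$ and $|b|+|c|+|\partial_yb|+|\partial_yc|\lesssim1$. If $V$ is Lipschitz with compact support and $g=D_tV+(b+ic)D_yV$, then
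\[
\sup_t\|V(t)\|\lesssim\|V(0)\|+\|V(\delta)\|+\int_0^\delta(\|V\|+\|g\|)\,dt .
\]
\end{proposition}
\begin{proof}
Write $1=\pi_++\pi_-$ with $\pi_\pm$ smooth, $\pi_+$ supported in $[0,\infty)$ and $\pi_-$ in $(-\infty,1]$. By \eqref{comm}, the functions $V_\pm=\pi_\pm(D_y)V$ satisfy
\[
\partial_tV_\pm=-b\,\partial_yV_\pm\pm c\lara{D_y}V_\pm+g_\pm,\qquad\|g_\pm\|\lesssim\|V\|+\|g\|.
\]
We integrate by parts in the term with $b$, and use $c\ge0$ and \eqref{comm} in the term with $c$. This gives $\pm\frac{d}{dt}\|V_\pm\|^2\ge-C\|V\|(\|V\|+\|g\|)$. Integrate over $[t,\delta]$ for $V_+$ and over $[0,t]$ for $V_-$.
\end{proof}

\section{Evolution operators with $C^{1,1}$ symbols}\label{sec_evol}

Throughout this section $a$ and $f$ are real functions on $[0,\delta]\times\R^{2N}$. They have compact support, are continuous together with their gradients in $w$, and are $C^{1,1}$ in $w$. The only quantitative assumption is
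\begin{equation}\label{hess}
|\nabla_w^2a|\le1,\qquad|\nabla_w^2f|\le1 .
\end{equation}
Let $\Phi_{s,t}$ be the flow of $H_a$ from time $t$ to time $s$. It distorts distances by a factor of at most $e^{|s-t|}$, and for small $\delta$ the map $\Phi_{s,t}-\mathrm{id}$ has Lipschitz constant at most $2\delta$. We assume that
\begin{equation}\label{condP}
\text{for every $w$, the function $t\mapsto f(t,\Phi_{t,0}w)$ does not take both signs.}
\end{equation}

\begin{theorem}\label{theo_evol}
Let $L=D_t+(a+if)^{\Wick}$. There are $\delta_0>0$ and $C$, depending only on $N$, such that for $\delta\le\delta_0$ and $u\in C^1([0,\delta];L^2(\R^N))$,
\[
\sup_t\|u(t)\|\le C\Big(\|u(0)\|+\|u(\delta)\|+\int_0^\delta\|Lu\|\,dt\Big).
\]
\end{theorem}

If the bound in \eqref{hess} is $M$ instead of $1$, a dilation in $t$ gives the same estimate for $\delta\le\delta_0/M$. The proof occupies the rest of the section. We set
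\[
v=Wu,\qquad G=\K v+\K WLu,\qquad \mathcal B=\|u(0)\|+\|u(\delta)\|+\int_0^\delta(\|u\|+\|Lu\|)\,dt .
\]
Proposition \ref{prop_conj} gives the pointwise equation
\begin{equation}\label{lifted}
(D_t-iH_a+a-\xi\cdot a_\xi)v+i(-iH_f+f-\xi\cdot f_\xi)v=O(G).
\end{equation}

\subsection{Geometry of the sign changes}

By \eqref{condP} the open sets
\[
\Om_\pm(t)=\{w:\ \pm f(s,\Phi_{s,t}w)>0\text{ for some }s\}
\]
are disjoint. Let $Z(t)$ be the complement of their union, which is not empty. The three sets are transported by the flow. We have $\pm f(t,\cdot)\ge0$ on $\Om_\pm(t)$ and $f(t,\cdot)=0$ on $Z(t)$. Let $d(t,w)$ be the distance from $w$ to $Z(t)$, taken with the sign $\pm$ in $\Om_\pm(t)$, and put
\[
R(t,w)=\max_s|\nabla f(s,\Phi_{s,t}w)|,\qquad\varrho=\lara{d}+R .
\]
The function $R$ is constant along the flow and $2$-Lipschitz in $w$, and $d$ is $1$-Lipschitz in $w$. Thus $\lara d$ and $\varrho$ are weights. Moreover $d$ is Lipschitz in $(t,w)$, and the bound on the distortion of distances gives
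\begin{equation}\label{dt}
|(\partial_t+H_a)d|\le|d|\quad\text{a.e.}
\end{equation}

\begin{proposition}\label{prop_geom}\leavevmode
\begin{itemize}
\item[(i)] $\big|f-|\nabla f|\,d\big|\le d^2/2$ everywhere.
\item[(ii)] Let $w_1\in Z(t)$ and $R=R(t,w_1)>0$. Choose $t_1$ such that $\nabla f(t_1,\Phi_{t_1,t}w_1)=R\nu$ with $|\nu|=1$. Suppose that $\delta$ and $r/R$ are small. Then for every $s$, inside the ball $B(\Phi_{s,t}w_1,r)$, the set $Z(s)$ is a graph over $\nu^\perp$ with Lipschitz constant $O(\delta+r/R)$, and $\Om_\pm(s)$ is the side into which $\pm\nu$ points. For $s=t_1$ this graph is the zero set of $f(t_1,\cdot)$.
\end{itemize}
\end{proposition}
\begin{proof}
$(i)$ Suppose that $d=d(t,w)>0$. On the closed ball of radius $d$ about $w$ the minimum of $f$ is $0$. The minimum of its affine Taylor polynomial at $w$ is $f-|\nabla f|d$, and the two minima differ by at most $d^2/2$. The case $d<0$ is symmetric, and $f=0$ when $d=0$.

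$(ii)$ On $B(\Phi_{t_1,t}w_1,4r)$ we have $|\nabla f(t_1,\cdot)-R\nu|\le4r$. So the zero set of $f(t_1,\cdot)$ in this ball is a graph of slope $O(r/R)$, and its two sides lie in $\Om_\pm(t_1)$. The graph lies in the closure of both of these disjoint open sets, hence in $Z(t_1)$. The assertion for other $s$ follows because $\Phi_{s,t_1}-\mathrm{id}$ has Lipschitz constant at most $2\delta$.
\end{proof}

Fix a small constant $c_1>0$ depending only on $N$, and let
\[
\Sigma(t)=\{w\in Z(t):\ R(t,w)\ge1/c_1\}.
\]
We denote by $\sigma_t$ the $(2N-1)$-dimensional Hausdorff measure on $\Sigma(t)$. By Proposition \ref{prop_geom}$(ii)$, unit balls have bounded $\sigma_t$-measure.

\subsection{The estimate on the hypersurfaces}

\begin{proposition}\label{prop_trace}
For all $t$ we have $\|v(t)\|_{L^2(\sigma_t)}\lesssim\mathcal B$.
\end{proposition}
\begin{proof}
\emph{Step 1: coordinates.} By Vitali's lemma we can cover $\Sigma(0)$ with balls $B(w_j,r_j)$, where $w_j\in\Sigma(0)$, $R_j=R(0,w_j)$ and $r_j=c_1R_j\ge1$, in such a way that the balls $B(w_j,r_j/5)$ are disjoint. Since $R$ is Lipschitz and $c_1$ is small, the balls $B(w_j,1000r_j)$ have bounded overlap.

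Fix $j$, and let $t_j$ and $\nu$ be the time and the direction given by Proposition \ref{prop_geom}$(ii)$. Put $w'=\Phi_{t_j,0}w_j$ and $e=J\nu$. On $B(w',100r_j)$ the unit vector field $H_f/|H_f|$, taken at time $t_j$, is close to $e$, has Lipschitz constant $O(1/R_j)$ and is tangent to the $C^{1,1}$ hypersurface $Z(t_j)$. Parametrize the cross section
\[
Z(t_j)\cap B(w',10r_j)\cap\{e\cdot(w-w')=0\}
\]
by its orthogonal projection $z$ onto $\{e,\nu\}^\perp$. Let $\gamma(s,z)$, $|s|\le40r_j$, be the integral curves of the unit field starting from this section, and set
\[
\Gamma(t,s,z)=\Phi_{t,t_j}\gamma(s,z).
\]
For each $t$ the map $\Gamma_t=\Gamma(t,\cdot,\cdot)$ is a uniformly bi-Lipschitz parametrization of a piece $S_j(t)$ of $Z(t)$. The part where $|s|\le4r_j$ contains $\Phi_{t,0}(\Sigma(0)\cap B(w_j,r_j))$. Moreover $\partial_s\Gamma$ is close to $e$, so that $1/2\le e\cdot\partial_s\Gamma\le2$.

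\emph{Step 2: $H_f$ is tangent to the $s$-curves at all times.} Write $\Gamma=(x,\xi)$, and let $\partial$ be one of the derivatives in $(s,z)$. Since $\partial_t\Gamma=H_a(t,\Gamma)$ is Lipschitz in $(s,z)$, we have almost everywhere
\[
\partial_t(\xi\cdot\partial x)=-a_x\cdot\partial x+\xi\cdot\partial(a_\xi)=\partial(\xi\cdot a_\xi-a).
\]
Hence
\begin{equation}\label{action}
\Gamma_t^*(\xi\,dx)-\gamma^*(\xi\,dx)=d_{s,z}\Theta,\qquad\Theta=\int_{t_j}^t(\xi\cdot a_\xi-a)(t',\Gamma_{t'})\,dt' .
\end{equation}
Pull-back by a Lipschitz map commutes with the exterior derivative in the sense of distributions, as one sees by mollifying the map. So $\Gamma_t^*\omega=\gamma^*\omega$ a.e., where $\omega$ is the symplectic form.

The vector $\partial_s$ lies in the kernel of $\gamma^*\omega$. Therefore, at almost every point, $\partial_s\Gamma$ spans the symplectic orthogonal of the hyperplane which is the range of $D\Gamma_t$. Since $f(t,\Gamma_t)=0$, the vector $H_f(t,\Gamma)$ belongs to the same line. Thus
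\begin{equation}\label{tangent}
H_f(t,\Gamma)=\mu\,\partial_s\Gamma\quad\text{a.e.}
\end{equation}
for a real function $\mu$. In addition $e\cdot H_f=\nu\cdot\nabla f\ge0$ on $S_j(t)$, because $\nu$ points into $\Om_+(t)$.

\emph{Step 3: reduction to a planar vector field.} For fixed $z$ define
\[
\vartheta(t,s)=\Theta(t,s,z)+\int_0^s(\xi\cdot\partial_sx)(t_j,s',z)\,ds',\qquad V=e^{-i\vartheta}v(t,\Gamma).
\]
For almost every $z$, \eqref{action} gives $\partial_t\vartheta=\xi\cdot a_\xi-a$ and $\partial_s\vartheta=\xi\cdot\partial_sx$. On $S_j(t)$ we have $f=0$ and, by \eqref{tangent}, $\xi\cdot f_\xi=\mu\,\partial_s\vartheta$. All the terms of order zero in \eqref{lifted} therefore cancel, and
\[
D_tV+i\mu D_sV=O(G).
\]
The coefficient $\mu$ need not be continuous, so we replace $s$ by
\[
y=r_j^{-1}e\cdot(\Gamma(t,s,z)-\Gamma(t,0,z)).
\]
This is a bi-Lipschitz change of variables. It transforms the equation into $D_tV+(b+ic)D_yV=O(G)$, where
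\[
b=r_j^{-1}e\cdot\big(H_a(t,\Gamma(t,s,z))-H_a(t,\Gamma(t,0,z))\big),\qquad c=r_j^{-1}e\cdot H_f(t,\Gamma(t,s,z))\ge0 .
\]
By \eqref{hess}, and since $|\nabla f|\lesssim R_j$ on $S_j(t)$, both coefficients are uniformly bounded and uniformly Lipschitz in $y$.

The range of $y$ contains $[-20,20]$, and $|s|\le4r_j$ implies $|y|\le8$. We multiply $V$ by a fixed cut-off function of $y$, supported in $(-20,20)$ and equal to $1$ on $[-8,8]$. This adds a term $O(|V|)=O(G)$ to the equation. After extending $b$ and $c$ as constants in $y$, Proposition \ref{prop_planar} gives
\[
\|v(t,\Gamma_t)\|_{L^2(|s|\le4r_j)}\lesssim\|G(0,\Gamma_0)\|_{L^2_s}+\|G(\delta,\Gamma_\delta)\|_{L^2_s}+\int_0^\delta\|G(t',\Gamma_{t'})\|_{L^2_s}\,dt' .
\]
Take the $L^2$ norm in $z$ and the $\ell^2$ norm in $j$, using Minkowski's inequality. By the bounded overlap and $r_j\ge1$, the sum over $j$ of the surface measures of the $S_j(t')$ gives bounded mass to unit balls. The assertion now follows from \eqref{trace}.
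\end{proof}

\subsection{The estimates away from the hypersurfaces}

Fix a smooth function $k\ge0$ with $k(s)=0$ for $s\le1$ and $k(s)=1$ for $s\ge2$. Set $K_\pm(t)=k(\pm\wt d\,)^w$, where the Gaussian mean $\wt d$ is taken in $w$. Note that $\wt d-d$ is bounded and $\nabla\wt d\in S(1)$.

\begin{proposition}\label{prop_pos}
For all $t$ we have $\pm\re(K_\pm^2f^{\Wick}u,u)\ge-C\|u\|^2$.
\end{proposition}
\begin{proof}
Replacing $f$ by $-f$ exchanges the two statements, so we consider $K_+$. Write $s_\pm=\max(\pm s,0)$ and define
\[
g(s)=\pi^{-1/2}\int(s-r)_+e^{-r^2}dr>0,\qquad q(s)=k(s)\big(s_+/g(s)\big)^{1/2}.
\]
Since $g(s)-s=g(-s)$, the function $q$ is smooth, $q'$ is a Schwartz function and $q(+\infty)=1$. The operator $q(\wt d\,)^w(f_+)^{\Wick}q(\wt d\,)^w$ is nonnegative. By (W1) it is enough to prove that
\[
E=k(\wt d\,)\sh k(\wt d\,)\sh\wt f-q(\wt d\,)\sh\wt{f_+}\sh q(\wt d\,)\in S(1).
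\]

Fix $w_0$ and let $\mS$ be the union of the classes $S(\lara{w-w_0}^j)$, with exponents and bounds independent of $w_0$. It is closed under $\sh$. If we show that $E\in\mS$, then evaluation at $w_0$ gives $E\in S(1)$.

Write $d_0=d(w_0)$ and $\nabla f(w_0)=\rho\nu$ with $\rho\ge0$, $|\nu|=1$. Put $\ell(w)=d_0+\nu\cdot(w-w_0)$. Taylor's formula and Proposition \ref{prop_geom}$(i)$, applied at $w_0$ and at $w$, give
\begin{equation}\label{freeze}
|f-\rho\ell|+\rho|d-\ell|\lesssim d_0^2+|w-w_0|^2 .
\end{equation}
Taking Gaussian means we obtain
\[
\wt f=\rho\ell+r_1,\qquad\wt{f_+}=\rho g(\ell)+r_2,\qquad r_1,\ r_2,\ \rho(\wt d-\ell)\in\lara{d_0}^2\mS .
\]
Also $\ell,g(\ell)\in\lara{d_0}\mS$. Let $\iota=1$ if $d_0>0$ and $\iota=0$ otherwise. For $F=k$ or $F=q$, and for every $j$,
\begin{equation}\label{decay}
F(\wt d\,)-\iota\in\lara{d_0}^{-j}\mS,\qquad\rho\big(F(\wt d\,)-F(\ell)\big)\in\lara{d_0}^{-j}\mS .
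\end{equation}
This holds because $F'$ is a Schwartz function and both $\wt d$ and $\ell$ differ from $d_0$ by $O(\lara{w-w_0})$. For the second relation we also use $F(\wt d\,)-F(\ell)=(\wt d-\ell)\int_0^1F'(\ell+s(\wt d-\ell))\,ds$.

By \eqref{decay}, modulo $\mS$ we may replace $F(\wt d\,)$ by $\iota$ in the terms of $E$ which contain $r_1$ or $r_2$, and by $F(\ell)$ in the others. Using (W3) we find
\[
E\equiv\rho\big(k(\ell)^2\ell-q(\ell)^2g(\ell)\big)+\iota(r_1-r_2)=\iota(r_1-r_2)\pmod{\mS}.
\]
Finally, $r_2-r_1$ is the Gaussian mean of $f_--\rho\ell_-$. If $d_0>0$ this function vanishes on $B(w_0,d_0)$, so it is $O(|w-w_0|^2)$ by \eqref{freeze}. Hence $\iota(r_1-r_2)\in\mS$.
\end{proof}

\begin{proposition}\label{prop_away}
Let $\mathcal U=\sup_t\|u(t)\|$ and $A\ge1$. For all $t$,
\begin{itemize}
\item[(i)] $\|K_\pm u(t)\|^2\lesssim\mathcal U\mathcal B$;
\item[(ii)] $\|v(t)\|_{L^2(\varrho\le A)}\lesssim A^2\mathcal B$.
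\end{itemize}
\end{proposition}
\begin{proof}
$(i)$ We have
\[
(\partial_t+H_{\wt a})\wt d(w)=\pi^{-N}\!\int e^{-|w-w'|^2}\Big[(\partial_t+H_a)d(w')+\big(H_{\wt a}(w)-H_a(w')\big)\cdot\nabla d(w')\Big]dw' .
\]
By \eqref{hess} and \eqref{dt} this symbol is in $S(\lara d)$. Since $k'$ has compact support, (W2) shows that $\partial_tK_\pm+i[a^{\Wick},K_\pm]$ is bounded. From $\partial_tu=-ia^{\Wick}u+f^{\Wick}u+iLu$ and Proposition \ref{prop_pos} we get
\[
\pm\frac{d}{dt}\|K_\pm u\|^2\ge-C\|u\|(\|u\|+\|Lu\|).
\]
Integrate over $[t,\delta]$ for $K_+$ and over $[0,t]$ for $K_-$.

$(ii)$ If $\varrho\le A$ at one point of a trajectory of $\partial_t+H_a$, then $\varrho\le2A$ on the whole trajectory. There $|f|+|\nabla f|\lesssim A^2$ by Proposition \ref{prop_geom}$(i)$, and so $|Wf^{\Wick}u|\lesssim A^2\K v$. Apply Proposition \ref{prop_conj} to $a$ alone. Since $a-\xi\cdot a_\xi$ is real, the derivative of $|v|$ along the trajectory is $O(A^2G)$. Integrate from time $0$ and take $L^2$ norms, recalling that the flow is uniformly bi-Lipschitz.
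\end{proof}

\subsection{Recovering the solution from its trace}

Let $\chi(s)=1-k(s)-k(-s)$. The part of $u$ not seen by $K_\pm$ is $\chi(\wt d\,)^wu$.

\begin{proposition}\label{prop_recover}
For all $t$,
\[
\|\chi(\wt d\,)^wu\|^2\lesssim\int|v|^2d\sigma_t+\int(\delta^{1/2}+\varrho^{-1/4})|v|^2dw .
\]
\end{proposition}
\begin{proof}
Let $g_0(s)=\pi^{-1/2}e^{-s^2}$. For a large constant $C_0$ we can write $C_0g_0=\chi^2+q_0^2$ with a real Schwartz function $q_0$. Set
\[
E=\chi(\wt d\,)\sh\chi(\wt d\,)+q_0(\wt d\,)\sh q_0(\wt d\,)-C_0\wt{\sigma_t}.
\]
Since $(\wt{\sigma_t}^wu,u)=\int|v|^2d\sigma_t$, by \eqref{weighted} it suffices to show that $E\in S(\delta^{1/2}+\varrho^{-1/4})$.

Each of the three terms of $E$ is in $S(\lara d^{-2})$. This proves the required bounds at the points where $\varrho$ is bounded or $\lara d\ge\varrho/10$. At any other point $w_0$, let $w_1$ be a nearest point of $Z(t)$. Then $R=R(t,w_1)\ge\varrho(t,w_0)/2$ is large. Apply Proposition \ref{prop_geom}$(ii)$ with $r=R^{1/2}$, and put $\ell(w)=\nu\cdot(w-w_1)$ and $\eta=\delta+R^{-1/2}$. In $B(w_1,r)$ the sets $Z(t)$ and $\Sigma(t)$ coincide with a graph of slope $O(\eta)$ through $w_1$. It follows that
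\[
\wt d-\ell,\quad\wt{\sigma_t}-g_0(\ell)\ \in\ \eta\,S(\lara{w-w_1}^2).
\]
Indeed, $\ell$ and $g_0(\ell)$ are the Gaussian means of the signed distance and of the surface measure of the hyperplane $\ell=0$. For $|w-w_1|\le r/4$ the bounds come from comparing the graph with this hyperplane. For $|w-w_1|\ge r/4$ they are trivial, since then $\eta\lara{w-w_1}\gtrsim1$.

If $\wt d$ and $\wt{\sigma_t}$ are replaced by $\ell$ and $g_0(\ell)$, then $E$ vanishes by (W3). Hence $E\in\eta S(\lara{w-w_1}^2)$, and
\[
|\partial^\alpha E(w_0)|\lesssim\min\big(\eta\lara{d(w_0)}^2,\lara{d(w_0)}^{-2}\big)\le\eta^{1/2}\lesssim\delta^{1/2}+\varrho(t,w_0)^{-1/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_evol}]
We have $u=K_+u+K_-u+\chi(\wt d\,)^wu$. Propositions \ref{prop_trace}, \ref{prop_away} and \ref{prop_recover} give
\[
\mathcal U^2\lesssim\mathcal U\mathcal B+A^4\mathcal B^2+(\delta^{1/2}+A^{-1/4})\,\mathcal U^2 .
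\]
For $A$ large and $\delta$ small this yields $\mathcal U\lesssim\mathcal B$. The term $\int\|u\|\,dt\le\delta\,\mathcal U$ in $\mathcal B$ is absorbed by decreasing $\delta_0$ once more.
\end{proof}

\section{Local solvability with $C^{1,1}$ coefficients}\label{sec_solv}

We now turn to a differential operator $P=\sum_{|\alpha|\le m}c_\alpha(x)D^\alpha$, $m\ge1$, on an open set $\Om\subseteq\R^n$. Its principal symbol is $p=\sum_{|\alpha|=m}c_\alpha\xi^\alpha$, and the principal coefficients are assumed to be at least $C^1$. The operator is of \emph{principal type} at $x_0$ if $\partial_\xi p(x_0,\xi_0)\ne0$ whenever $p(x_0,\xi_0)=0$ and $\xi_0\ne0$.

If $\partial_{\xi_1}p\ne0$ at such a point, the polynomial $p$ has a simple complex root $\xi_1=-\lambda(x,\xi')$ nearby, where $\xi=(\xi_1,\xi')$. Both $\lambda$ and the quotient $(\xi_1+\lambda)/p$ are smooth functions of $\xi$ and of the values $c_\alpha(x)$. So they are, together with their $\xi$-derivatives, as regular in $x$ as the coefficients.

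\begin{definition}\label{def_P}
An operator of principal type satisfies condition {\rm(P)} at $x_0$ if, for every $\xi_0\ne0$ with $p(x_0,\xi_0)=0$, there are orthogonal coordinates with $\partial_{\xi_1}p(x_0,\xi_0)\ne0$ and a neighborhood of $(x_0,\xi_0')$ in which $\im\lambda$ does not take both signs on any integral curve of $\partial_{x_1}+H_{\re\lambda}$. Here the Hamilton field is taken in $(x',\xi')$.
\end{definition}

For smooth coefficients this is the condition of \cite{NT}. In that case it does not depend on the factorization \cite[Section 26.4]{H}.

\begin{theorem}\label{theo_main}
Let $c_\alpha\in C^{1,1}$ for $|\alpha|=m$ and $c_\alpha\in L^\infty$ for $|\alpha|<m$. Assume that $P$ is of principal type and satisfies {\rm(P)} at $x_0$. Then for every $\kappa>0$ there is a neighborhood $U$ of $x_0$ such that
\begin{equation}\label{apriori}
\|u\|_{H^{m-1}}\le\kappa\|Pu\|,\qquad\|u\|\le\kappa\|P^*u\|_{H^{1-m}},\qquad u\in\Cinfc(U).
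\end{equation}
For every $F\in L^2(U)$ there is $u\in H^{m-1}(\R^n)$ with $Pu=F$ in $U$ and $\|u\|_{H^{m-1}}\le\kappa\|F\|$.
\end{theorem}
\begin{proof}
We take $x_0=0$ and cut off the coefficients outside a neighborhood of $0$. Let $Q=\sum_{|\alpha|=m}c_\alpha r_\alpha(D)$, where $r_\alpha$ is real, smooth and equal to $\xi^\alpha|\xi|^{1-m}$ for $|\xi|\ge1$. Put $p_1=|\xi|^{1-m}p$. Let $\delta$ be small, $u\in\Cinfc(B(0,\delta/4))$ and $v=\lara D^su$, where $s=0$ or $s=m-1$.

\emph{Step 1: one frequency block.} We claim that every $\xi_0\ne0$ has a neighborhood $\mathcal V$ with the following property. If $\psi\in\Cinfc(\mathcal V)$, $v_h=\psi(hD)v$ and $0<h\le\delta$, then
\begin{equation}\label{block}
\|v_h\|\le C\delta(\|Qv_h\|+\|v_h\|)+C_\delta h\|v\|,
\end{equation}
with $C$ independent of $\delta$ and $h$.

Suppose that a symbol $e(x,\xi)$ and all its $\xi$-derivatives decrease rapidly in $\xi$, uniformly in $x$. Then the kernel of $e(x,hD)$ is $O(h^{-n}\lara{(x-y)/h}^{-\infty})$. Such an operator is bounded, and it commutes with Lipschitz functions up to $O(h)$. Therefore
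\begin{equation}\label{factor}
\|(ep_1)(x,hD)v_h\|\lesssim h(\|Qv_h\|+\|v_h\|).
\end{equation}
The same kernel bound shows that $v_h$, and its image under any such operator, is $O(h^\infty\lara x^{-\infty})\|v\|$ for $|x|\ge\delta/3$. If $p(0,\xi_0)\ne0$ we choose $e$ with $ep_1=1$ near $(0,\xi_0)$, and \eqref{block} follows.

If $p(0,\xi_0)=0$ we use the coordinates of Definition \ref{def_P} and write $t=x_1$. Let $\lambda_1=\chi_1\re\lambda+i\chi_2\im\lambda$, where $\chi_1,\chi_2\ge0$ are cut-off functions of $(x',\xi')$ with small supports, $\chi_2=1$ near $(0,\xi_0')$ and $\chi_1=1$ near $\supp\chi_2$. For small $\delta$, a trajectory of $\partial_t+H_{\re\lambda_1}$ which meets $\supp\chi_2$ stays where $\chi_1=1$ for $|t|\le\delta/2$. Hence $\im\lambda_1$ does not take both signs on any trajectory over this time interval. Choose $e$ with $ep_1=\xi_1+\lambda_1$ near $(0,\xi_0)$. For small $\mathcal V$, \eqref{factor} gives in $L^2(|t|\le\delta/2)$
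\[
\|(D_t+h^{-1}\lambda_1(t,x',hD'))v_h\|\lesssim\|Qv_h\|+\|v_h\|+O(h^\infty)\|v\|.
\]
The unitary dilation $x'=h^{1/2}y$ transforms $h^{-1}\lambda_1(t,x',hD')$ into $b(t,y,D_y)$, where
\[
b(t,w)=h^{-1}\lambda_1(t,h^{1/2}w).
\]
The Hessian of $b=a+if$ in $w$ is bounded independently of $h$, and \eqref{condP} holds.

Moreover $b(t,y,D_y)-b^{\Wick}$ is uniformly bounded. Indeed, $\wt b(t,y,D_y)-b^{\Wick}$ is bounded by (W2). In the original variables, $b-\wt b$ is $h^{-1}$ times the difference between $\lambda_1$ and its Gaussian mean at scale $h^{1/2}$. All $\xi'$-derivatives of $\lambda_1$ are $C^{1,1}$ with compact support, so the kernel bound above applies to this symbol uniformly in $h$.

We can thus apply Theorem \ref{theo_evol} on $|t|\le\delta/2$. The boundary terms are $O(h^\infty)\|v\|$, and the Cauchy--Schwarz inequality in $t$ gives \eqref{block}.

\emph{Step 2: summation.} Choose finitely many functions $\psi$ as in Step 1, supported in $1/2<|\xi|<4$, such that the sets $\{\psi=1\}$ cover $1\le|\xi|\le2$. For each of them apply \eqref{comm} to $A_0=\sum_{j\ge0}\pm\psi(2^{-j}D)$ and average over the signs. This gives $\sum_j\|[\psi(2^{-j}D),Q]v\|^2\lesssim\|v\|^2$. Summing the squares of \eqref{block} over $h=2^{-j}\le h_0$ we obtain
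\[
\|v\|\le C\delta(\|Qv\|+\|v\|)+C_\delta h_0\|v\|+\|\widehat v\|_{L^2(|\xi|\le2/h_0)} .
\]
If $\supp u\subseteq B(0,r)$, the last term is at most $C_{h_0}r^{n/2}\|v\|$. We choose $\delta$, then $h_0$, then $r$ small, and conclude that $\|v\|\le C\delta\|Qv\|$ with $C$ independent of $\delta$.

\emph{Step 3: conclusion.} The operator $P\lara D^{1-m}-Q$ is bounded on $L^2$. Taking $s=m-1$ and $\delta$ small we get the first estimate in \eqref{apriori}. By the commutator theorem, $\lara D^{1-m}P^*-\sum_{|\alpha|=m}\overline{c_\alpha}r_\alpha(D)$ is also bounded. Since $\overline p$ satisfies (P), the case $s=0$ gives the second estimate.

By that estimate, $P^*\varphi\mapsto(\varphi,F)$, $\varphi\in\Cinfc(U)$, is a functional of norm at most $\kappa\|F\|$ on a subspace of $H^{1-m}$. The Hahn--Banach theorem provides the solution.
\end{proof}

\begin{remark}\label{rem_uniform}
Consider a family of operators with smooth coefficients, each satisfying (P) in $\Om$. Suppose that the principal coefficients are bounded in $C^2$, that the others are bounded in $L^\infty$, and that $|p|+|\partial_\xi p|\ge c>0$ on $\Om\times S^{n-1}$. Then one neighborhood $U$ serves for the whole family. In fact the implicit function theorem gives the factorizations on sets of uniform size and with uniform bounds, the sign condition holds for all of them, and no other information on $P$ enters the proof.
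\end{remark}

\section{A non-solvable operator with $C^{1,\theta}$ coefficients}\label{sec_counter}

We show that Theorem \ref{theo_main} is sharp by means of an operator of the form
\begin{equation}\label{example}
P=D_tD_y+\tfrac12D_x^2+V(t,x)D_y^2+i\beta(t)D_xD_y
\end{equation}
in $\R^3$, with $V$ and $\beta$ real. The real part of its symbol $p=\tau\eta+\xi^2/2+V\eta^2+i\beta\xi\eta$ is a nondegenerate quadratic form, so $P$ is of principal type. Since $V$ does not depend on $y$, $Pu$ is defined for every $u\in L^1_{\mathrm{loc}}$.

We shall take $V=-S_t-S_x^2/2$. By this Hamilton--Jacobi equation the rays cannot cross the surface $\xi=\eta S_x$. If $S$ oscillates fast enough, however, the waves feel only the mean value of $V$, and this pushes them across.

\begin{theorem}\label{theo_counter}
There are a function $\beta\in\Cinf(\R)$ and a function $V\in\bigcap_{\theta<1}C^{1,\theta}(\R^2)$, smooth for $t\ne0$, such that
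\begin{itemize}
\item[(i)] the operator \eqref{example} satisfies {\rm(P)} at every point;
\item[(ii)] for some $F\in\Cinf(\R^3)$ the equation $Pu=F$ has no solution $u\in L^1_{\mathrm{loc}}$ in any neighborhood of $0$.
\end{itemize}
\end{theorem}
\begin{proof}
\emph{Step 1: the coefficients.} For $k\ge1$ let $I_k=[4^{-k},2\cdot4^{-k}]$. Choose a bounded smooth $\beta\ge0$ which is positive exactly on $(0,\infty)\setminus\bigcup_kI_k$.

Fix $k$ and a real function $a\in\Cinfc(\operatorname{int}I_k)$ with $\int a^2=1$. Let $A(t,x)=2a(t)(1+2x)^{1/2}\chi_0(x)$, where $\chi_0\in\Cinfc(-1/4,1/4)$ equals $1$ for $|x|\le1/8$. For a large parameter $\Lambda$ set
\[
\ell=\Lambda^{-5k},\qquad h=\ell^2\Lambda^3,\qquad\vartheta=x/\ell+\Lambda^2t,\qquad S_k=\ell^2\Lambda^2A\cos\vartheta,
\]
and $V_k=-\partial_tS_k-(\partial_xS_k)^2/2$. Then
\begin{equation}\label{Vk}
h^{-1}V_k=\Lambda A\sin\vartheta-\tfrac12\Lambda(A\sin\vartheta-\ell A_x\cos\vartheta)^2-\Lambda^{-1}A_t\cos\vartheta .
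\end{equation}
In particular $\|V_k\|_{C^{1,1-1/k}}=O(\ell^{1/k}\Lambda^4)=O(\Lambda^{-1})$. Here and in Step 3 the constants may depend on $k$ but not on $\Lambda$. The value $\Lambda=\Lambda_k$ will be fixed in Step 4, and we put $V=\sum_kV_k$ and $S=\sum_kS_k$.

\emph{Step 2: condition} (P). At a characteristic point with $\eta\ne0$ we solve for $\tau$ and find $\lambda=\xi^2/(2\eta)+V\eta+i\beta\xi$. Along an integral curve $\eta$ is constant, $\dot x=\xi/\eta$ and $\dot\xi=-V_x\eta$. For $t>0$ the function $S$ is smooth, and $\zeta=\xi/\eta-S_x$ satisfies $\dot\zeta=-S_{xx}\zeta$. So $\zeta$ has constant sign there. Since $\beta S=0$ we have $\im\lambda=\beta\eta\zeta$ for $t>0$, while $\im\lambda=0$ for $t\le0$.

At a characteristic point with $\eta=0$ we have $\xi=0$ and $\tau\ne0$, and we solve for $\eta=-\lambda$. The equation is $(\tau+i\beta\xi)\lambda-V\lambda^2=\xi^2/2$. Hence $\lambda=\xi^2\mu$ with a $C^1$ function $\mu$ close to $1/(2\tau)$, and
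\[
\im\lambda=-\beta\xi^3\,\frac{\re\mu}{\tau-2V\re\lambda}.
\]
The quotient is positive, and $\xi$ has constant sign along the integral curves because $\dot\xi=O(\xi^2)$. This proves $(i)$.

\emph{Step 3: approximate solutions of $P^*v=0$.} We work for $|x|,|y|\le2^{-k-3}$ and for $t$ in a neighborhood $I_k'\subseteq(0,4^{1-k})$ of $I_k$ which meets no other $I_j$. There $V=V_k$. Fix $t_*\in I_k$ and put
\[
s(t)=\int_{t_*}^t\beta,\qquad\varphi=-x+(1+2x)\int_{-\infty}^ta^2+i|s(t)| .
\]
The phase $\varphi$ is smooth, since $s=0$ on $I_k$. We have $\varphi_x=-1$ before $I_k$ and $\varphi_x=1$ after it. Consequently $\varphi_t-i\beta\varphi_x=A^2/4$.

Apply $hP^*$ to $e^{iy/h+i\Lambda\varphi}u(t,x,y,\vartheta)$, where $u$ is $2\pi$-periodic in $\vartheta$ and independent of $\vartheta$ for $t\notin\supp a$, so that $\beta D_\vartheta u=0$. Conjugation by $e^{iy/h}$ turns $hP^*$ into
\[
(1+hD_y)(D_t-i\beta D_x)+\tfrac12hD_x^2+h^{-1}V_k(1+hD_y)^2 .
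\]
By \eqref{Vk}, the operator acting on $u$ is then the finite sum
\[
\tfrac12\Lambda^3D_\vartheta^2+\Lambda^2D_\vartheta+\Lambda Y+L_0+\sum_{l\ge1}\Lambda^{-l}L_l ,
\]
where
\[
Y=A\sin\vartheta+\tfrac14A^2\cos2\vartheta,\qquad L_0=D_t-i\beta D_x .
\]
The $L_l$ are differential operators independent of $\Lambda$. Their coefficients are smooth, periodic in $\vartheta$, and independent of $\vartheta$ for $t\notin\supp a$. Note that $Y$ has mean value zero in $\vartheta$.

Write $u=\sum_j\Lambda^{-j}u_j$ and $u_j=m_j+o_j$, where $m_j=[u_j]$ is the mean value in $\vartheta$. Terms with negative index are zero. The equations to be solved are
\begin{equation}\label{hier}
\tfrac12D_\vartheta^2o_j+D_\vartheta o_{j-1}+Yu_{j-2}+\sum_{l\ge0}L_lu_{j-3-l}=0 .
\end{equation}
The oscillating part of \eqref{hier} determines $o_j$ from $o_{j-1}$ and $u_0,\dots,u_{j-2}$. By induction $o_j=0$ for $t\notin\supp a$. The mean value of \eqref{hier}, with $j+3$ in place of $j$, reads
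\begin{equation}\label{mean}
L_0m_j=F_j:=-[Yo_{j+1}]-\sum_{l\ge1}[L_lu_{j-l}].
\end{equation}
The unknowns are therefore found in the order $o_0=o_1=0$, $m_0$, $o_2$, $m_1$, $o_3,\dots$

Given a large integer $M$, we solve \eqref{mean} modulo $O(|s|^M)$ by
\[
m_j=\sum_{l=0}^M\mathcal I^l\Big(m_j^*+i\int_{t_*}^tF_j\Big),\qquad\mathcal Im=i\int_{t_*}^t\beta\,\partial_xm .
\]
Here $m_0^*(x,y)$ is a nonzero test function supported in $|x|,|y|<2^{-k-3}$, and $m_j^*=0$ for $j\ge1$. None of these operations enlarges the support in $(x,y)$.

Let $\chi_1\in\Cinfc(I_k')$ be equal to $1$ near $I_k$, and set
\[
v_k=\chi_1(t)\,e^{iy/h+i\Lambda\varphi}\sum_{j=0}^M\Lambda^{-j}u_j(t,x,y,x/\ell+\Lambda^2t).
\]
We have $|s|^Me^{-\Lambda|s|}=O(\Lambda^{-M})$, and $|s|$ is bounded below on $\supp\chi_1'$. Hence $\|P^*v_k\|_\infty=O(h^{-1}\Lambda^{2-M})$. Moreover $\|v_k\|_{C^l}=O(h^{-l})$ for every $l$, and $\|v_k\|$ is bounded below as $\Lambda\to\infty$.

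\emph{Step 4: conclusion.} For each $k$ choose first $M$ and then $\Lambda_k$ large. We can arrange that the corresponding numbers $h_k\le2^{-k}$ decrease, that $\|V_k\|_{C^{1,1-1/k}}\le2^{-k}$, and that
\begin{equation}\label{quasi}
\|v_k\|^2\ge h_k,\qquad\|P^*v_k\|_\infty\le h_k^{2k},\qquad\|v_k\|_{C^l}+\|V_k\|_{C^l}\le h_k^{-l-1}\quad(l\le k).
\end{equation}
Then $V\in C^{1,\theta}$ for all $\theta<1$, and the supports of the $v_k$ shrink to the origin.

Testing on $F=v_k$ shows that the functionals $F\mapsto h_k^{-2k}(F,v_k)$ are not equicontinuous on $\Cinf(\R^3)$. By the Banach--Steinhaus theorem they are unbounded at some $F$. If $Pu=F$ near $0$ with $u\in L^1_{\mathrm{loc}}$, then $|(F,v_k)|=|(u,P^*v_k)|\le Ch_k^{2k}$ for large $k$, a contradiction.
\end{proof}

\section{Solvability in the dual $\LL(\Gc(\Om),\wt\C)$}\label{sec_dual}

We finish with operators whose coefficients belong to the Colombeau algebra $\G(\Om)$. As in \cite{G06}, they act on the dual by $PT(v)=T({}^tPv)$, $v\in\Gc(\Om)$. A functional $T$ is \emph{basic} if $Tv=[(T_\eps v_\eps)_\eps]$ for a net of distributions such that, on each compact set, $|T_\eps\varphi|\le\eps^{-j}\|\varphi\|_{C^j}$ for some $j$ and all small $\eps$. In the next theorem no slow scale assumption is made: the derivatives which are not mentioned may have any moderate growth.

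\begin{theorem}\label{theo_dual}
Let $P$ be a differential operator with coefficients in $\G(\Om)$. Assume that it has a representative $(P_\eps)_\eps$ such that each $P_\eps$ satisfies {\rm(P)} in $\Om$, $|p_\eps|+|\partial_\xi p_\eps|\ge c>0$ on $\Om\times S^{n-1}$, and the lower order coefficients are bounded in $L^\infty$.
\begin{itemize}
\item[(i)] If the principal coefficients are bounded in $C^2$, then every point of $\Om$ has a neighborhood $U$ such that, for every $F\in\G(\Om)$, the equation $PT=F$ has a basic solution $T\in\LL(\Gc(U),\wt\C)$.
\item[(ii)] If they are only bounded in $C^{1,\theta}$ for every $\theta<1$, there may be a point and an $F\in\G(\Om)$ such that $PT=F$ has no solution, basic or not, in any neighborhood of that point.
\end{itemize}
\end{theorem}
\begin{proof}
$(i)$ By Theorem \ref{theo_main} and Remark \ref{rem_uniform} there are a neighborhood $U\Subset\Om$, independent of $\eps$, and solutions of $P_\eps T_\eps=F_\eps$ in $U$ with $\|T_\eps\|_{H^{m-1}}\le\|F_\eps\|_{L^2(U)}$. The right-hand side is moderate, so $(T_\eps)_\eps$ defines a basic solution.

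$(ii)$ Let $P_\eps$ be the operator \eqref{example} with $V$ replaced by the finite sum $\sum_{h_k\ge\eps}V_k$. These sums are bounded in every $C^{1,\theta}$, and they are moderate by \eqref{quasi}. Each $P_\eps$ satisfies (P) by Step 2 of the previous proof.

Put $v_\eps=v_k$ if $\eps=h_k$ and $v_\eps=0$ otherwise. This defines an element $v$ of $\Gc(U)$ for every neighborhood $U$ of $0$. The net $(P_\eps^*v_\eps)_\eps$ is moderate, and its supremum norm is negligible by \eqref{quasi}. It is therefore negligible \cite[Theorem 1.2.3]{GKOS}, that is, ${}^tP\overline v=0$. If $PT=v$ in $U$, then $\int|v|^2=T({}^tP\overline v)=0$ in $\wt\C$. This contradicts $\|v_k\|^2\ge h_k$.
\end{proof}

\end{document}
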